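\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{MainCorollary}[Theorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Cited}[Proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Proposition]{Remark}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title[Berger's Conjecture for $S^3$ and $\C P^2$]{Berger's Conjecture for the 3-Sphere and the Complex Projective Plane}
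\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed simply connected Riemannian manifold all of whose geodesics are closed. Berger conjectured that the prime geodesics all have the same length. Gromoll and Grove proved this for $S^2$, and Radeschi and Wilking for $S^n$ with $n\geq 4$. In this paper we prove it for $S^3$ and for manifolds homotopy equivalent to $\C P^2$. The conjecture therefore holds for all spheres and in all dimensions up to five. The main tool is a comparison of two polarizations of the action, modelled on Kragh's computation of the Maslov bundle. It determines how reversing the geodesics acts on the orientations of the negative bundles.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $M$ be a closed connected Riemannian manifold of dimension $n$. It is called \emph{Besse} if all its geodesics are closed, and \emph{Zoll} if in addition all prime geodesics have the same length. By a theorem of Wadsley \cite{Wad} the geodesics of a Besse manifold have a common period, but most lens spaces are Besse and not Zoll. Berger's conjecture states that a \emph{simply connected} Besse manifold is Zoll (see \cite{Bes} and \cite{RW}).

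By the Bott--Samelson theorem, in the form given in \cite{FLS}, a simply connected Besse manifold has the integral cohomology ring of a compact rank one symmetric space. So the conjecture splits into cases according to this model. Gromoll and Grove settled the case of $S^2$ in \cite{GG}. Radeschi and Wilking proved in \cite{RW} that the energy of any simply connected Besse manifold is perfect for rational equivariant cohomology, and they used this to settle the case of topological spheres of dimension at least four. Building on this, Lin and Schmidt showed in \cite{LS} that a Besse metric on $\R P^n$ has constant curvature when $n\neq 3$. To our knowledge the conjecture has remained open for $S^3$, and for every projective model that is not a sphere. In this paper we prove the following theorem.

\begin{Theorem}\label{thm:main}
A Besse manifold which is homotopy equivalent to $S^3$ or to $\C P^2$ is Zoll.
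\end{Theorem}

\begin{MainCorollary}\label{cor:spheres}
Berger's conjecture holds for all spheres of dimension at least two, and for all manifolds of dimension at most five.
\end{MainCorollary}

\begin{MainCorollary}\label{cor:rp3}
Every Besse metric on $\R P^3$ has constant curvature.
\end{MainCorollary}

\begin{Remark}
We do not settle the cases modelled on $\C P^m$ with $m\geq3$, on $\mathbb{H}P^m$ with $m\geq 2$, or on the Cayley plane. Note also that any proof has to use that geodesics can be reversed. Indeed, the rational Katok metrics (see \cite{Zil}) are irreversible Finsler metrics on $S^3$ and $\C P^2$ which are Besse and not Zoll.
\end{Remark}

The idea we start from is taken from Kragh's construction of the Viterbo transfer on spectra \cite{Kra}. The Hessian of the action has infinite index, and one needs a polarization to extract a finite dimensional negative bundle from it. Kragh compares two polarizations by splitting loops into Fourier modes, and finds that the results differ by a virtual bundle on the loop space, the Maslov bundle. Failure of orientability for such bundles is the source of the twisted signs in Viterbo's theorem (see also \cite{Abo}). On a Besse manifold there are again two polarizations. One comes from the cotangent fibers and the other from a complex structure preserved by the geodesic flow. We compare them while keeping track of the reversal of loops.

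\medskip
\noindent\textbf{Outline of proof of Theorem 1:}
In Section~\ref{sec:energy} we recall that the energy is a Morse--Bott function on the free loop space. Each critical manifold $C$ has a symplectic orbifold $X_C=C/S^1$ of oriented geodesics. Reversal never fixes an oriented geodesic, and playing this against the cohomology of $C$ is the strategy of \cite{RW}. For spheres of dimension at least four the higher critical manifolds do not interfere with the lowest one in the relevant degrees. In our two cases they may, and we have to understand them as well.

In Section~\ref{sec:forms} we carry out the comparison of polarizations. It shows that the negative bundles have complex orientations, up to a single local system $\cO$ on the loop space. Reversal is anti-linear, so its effect on these orientations is determined by the index. In Section~\ref{sec:cohomology} we combine this with the perfectness theorem of \cite{RW}.

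The sign obtained this way is enough for $\C P^2$, as we show in Section~\ref{sec:cp2}. For $S^3$ it shows that there are no isolated short geodesics. In Section~\ref{sec:exceptional} we then use the intersection form of the space of geodesics to prove that the short geodesics, if there are any, form a single lens space with fundamental group of even order. The resulting $2$-torsion class has to be killed by the double cover of a short geodesic. In Section~\ref{sec:double} we use the symmetry of this double cover to show that it is not.

\section{The Energy Integral on Besse Manifolds}\label{sec:energy}

In this section we fix notation and collect some elementary facts. Here and in the next section $M$ is any oriented Besse manifold of dimension $n\geq3$, scaled so that the least common period of its geodesics is $1$.

\subsection{Critical manifolds}

Let $Y$ be the unit tangent bundle, with contact form $\alpha=p\,dq$ and geodesic flow $\varphi_t$. This flow is an effective action of $S^1=\R/\Z$ with finite stabilizers, and $M$ is Zoll precisely when the action is free. Put $X=Y/S^1$. The involution $\sigma(v)=-v$ satisfies $\sigma^*\alpha=-\alpha$ and $\sigma\varphi_t=\varphi_{-t}\sigma$, so it extends the action to $\Or(2)$. It has no fixed point on $X$. Indeed, $\varphi_tv=-v$ would give $\varphi_{t/2}v=-\varphi_{t/2}v$.

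Let $e\in H^2_{S^1}(Y;\Q)=H^2(X;\Q)$ be the first Chern class of the trivial line bundle on which $S^1$ acts with weight one. It is represented by $d\alpha$, and $\sigma^*e=-e$.

Let $\Lambda$ be the Hilbert manifold of $H^1$-loops $\R/\Z\to M$, with $M\subset \Lambda$ the constant loops, and let $E(\gamma)=\int|\gamma'|^2dt$. The group $\Or(2)$ acts by reparametrization, and we write $(\rho\gamma)(t)=\gamma(-t)$. We use the standard equivariant Morse theory of $E$ (see e.g.\ \cite{Kli} and \cite{RW}).

A \emph{critical manifold of length} $\ell>0$ is a component $C$ of the fixed set of $\varphi_\ell$, considered as the set of loops $t\mapsto\exp(t\ell v)$ with $v\in C$. The same subset of $Y$ occurs for many lengths, and these count as different critical manifolds. Since $\varphi_\ell$ has finite order, $C$ is a closed contact submanifold whose tangent space is the fixed space of $d\varphi_\ell$. So $C$ is non-degenerate in the sense of Bott. We denote its negative bundle by $N_C$ and the rank of this by $\ind C$.

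The quotient $X_C=C/S^1$ is a connected symplectic orbifold, so the top power of $e$ is non-zero on it. We also have $H^*_{S^1}(C;\Q)=H^*(X_C;\Q)$. On the critical manifolds $\rho$ acts as $\sigma$, and we call $C$ \emph{symmetric} if $\sigma C=C$. The Lefschetz fixed point theorem gives the following.

\begin{Lemma}\label{lem:lef}
If $C$ is symmetric then $\sigma$ has Lefschetz number $0$ on $X_C$. In particular $X_C$ is not a point.
\end{Lemma}

\subsection{Rotation numbers}

The contact distribution $\xi=\ker\alpha$ at $v$ consists of the pairs $(V,P)$ of vectors perpendicular to $v$. These are the initial values of a Jacobi field and its derivative. We have
\begin{align*}
  d\alpha((V,P),(V',P'))=\langle P,V'\rangle-\langle V,P'\rangle
  \qquad\text{and}\qquad d\sigma(V,P)=(V,-P).
\end{align*}
Averaging a metric on $\xi$ over $\Or(2)$ and using polar decomposition, we get a $d\alpha$-compatible complex structure $J$ for which the flow is unitary and $\sigma$ is anti-linear. The oriented Lagrangian subbundle $\{V=0\}$ trivializes the complex line bundle $\det(\xi,J)$. In this trivialization we write
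\begin{align*}
  \det d\varphi_t(y)=\exp(2\pi i\,b(t,y)),
\end{align*}
with $b\colon\R\times Y\to\R$ continuous and $b(0,y)=0$. Then $\mu=b(1,y)$ is an integer which does not depend on $y$.

\begin{Lemma}\label{lem:mu}
We have $c_1(\xi)=\mu e$ in $H^2(X;\Q)$. If $\varphi_\ell y=y$ then $b(\ell,y)=\mu\ell$.
\end{Lemma}

\begin{proof}
The function $\tilde b(t,y)=b(t,y)-\mu t$ is $1$-periodic in $t$ and satisfies $\tilde b(s+t,y)=\tilde b(s,\varphi_ty)+\tilde b(t,y)$. Integrating over $s\in[0,1]$ gives $\tilde b(t,y)=f(\varphi_ty)-f(y)$, where $f(y)=-\int_0^1\tilde b(s,y)ds$. This proves the second statement. It also shows that after changing the trivialization by $\exp(2\pi if)$ the circle acts on $\det\xi$ with weight $\mu$, which proves the first.
\end{proof}

For a critical manifold $C$ of length $\ell$, choose real numbers $a_1,\dots,a_{n-1}$ such that the $\exp(2\pi ia_\nu)$ are the eigenvalues of $d\varphi_\ell$ on $(\xi,J)$ along $C$, and such that $\sum_\nu a_\nu=\mu\ell$. We call these \emph{rotation numbers}, and define
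\begin{align}\label{eq:j}
  j_C=\sum_{\nu=1}^{n-1}\lceil a_\nu\rceil .
\end{align}
This does not depend on the choice. The number of integers among the $a_\nu$ is $\tfrac12\dim X_C$.

\section{Two Polarizations of the Action}\label{sec:forms}

In this section we prove the following proposition. For a real vector bundle $N$ we let $o(N)$ denote its double cover of orientations.

\begin{Proposition}\label{prop:sign}
There is a double cover $\cO\to\Lambda$, with a lift of the involution $\rho$, such that for all critical manifolds $C$:
\begin{itemize}
\item[(a)] $\ind C=2j_C-(n-1)$;
\item[(b)] there are isomorphisms $\theta_C\colon o(N_C)\to\cO_{\mid C}$ satisfying
\begin{align*}
  \theta_{\sigma C}\circ\rho=(-1)^{j_C}\rho\circ\theta_C .
\end{align*}
\end{itemize}
\end{Proposition}

Part (a) is a case of the classical relation between the Morse and Maslov indices \cite{Dui}, and orientability of the negative bundles was studied in \cite{RW}. What we need beyond this is the sign in (b). It suffices to construct $\cO$ over the smooth loops, since their inclusion into $\Lambda$ is a weak equivalence.

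\subsection{Relative orientations}

Let $q$ and $q'$ be Fredholm quadratic forms on a real Hilbert space, with $q-q'$ compact. Orthogonal projection from the strictly negative spectral subspace of $q$ to that of $q'$ is a Fredholm operator. We write $i(q,q')$ for its index and $o(q,q')$ for the set of orientations of its determinant line. We use the following standard properties (see \cite[Chapter 2]{Abb} and \cite{AM}).
\begin{itemize}
\item[O1:] Both are independent of the inner product, natural under isomorphisms and compatible with direct sums. In a continuous family where both nullities are constant, $i$ is locally constant and $o$ is a double cover.
\item[O2:] We have $i(q,q'')=i(q,q')+i(q',q'')$, and there are natural associative isomorphisms $o(q,q')\otimes o(q',q'')\cong o(q,q'')$.
\item[O3:] If the space is complex and both forms are Hermitian, then $i(q,q')$ is even and $o(q,q')$ contains the complex orientation. This is compatible with O2. An anti-linear isomorphism takes the complex orientation to $(-1)^{i(q,q')/2}$ times the complex orientation.
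\end{itemize}

For a smooth loop $\gamma$ let $\cH_\gamma$ be the space of $H^{1/2}$-sections $z=P+iV$ of $\gamma^*TM\otimes\C$. This bundle has the symplectic form $\omega(z,z')=\langle P,V'\rangle-\langle V,P'\rangle$. For a connection $\cD$ preserving $\omega$ define
\begin{align*}
  A_{\cD}(z)=\int_0^1\omega(z,\cD z)\,dt .
\end{align*}
The kernel of this form consists of the periodic parallel sections, and the form is Hermitian when $\cD$ is unitary. For the Levi-Civita connection we write $A=A_\nabla=2\int\langle P,\nabla V\rangle dt$. Let $\cQ_\gamma$ be the set of forms which differ from $A$ by a compact form. It contains all the $A_\cD$. The reversal
\begin{align*}
  \rho\colon\cH_\gamma\to\cH_{\rho\gamma},\qquad(\rho z)(t)=-\overline{z(-t)},
\end{align*}
is anti-linear and preserves $A$.

For a bounded $L^2$-symmetric operator $K$ on vector fields along $\gamma$ define
\begin{align*}
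  Q_K(z)=A(z)-\int|P|^2dt+\int\langle KV,V\rangle dt\ \in\cQ_\gamma .
\end{align*}
Its kernel is given by $P=\nabla V$ and $(-\nabla^2+K)V=0$. In particular the form $Q_1$, where $K$ is the identity, is non-degenerate for every loop. It is preserved by $\rho$, and it represents the polarization by cotangent fibers.

\begin{Lemma}\label{lem:fourier}
Let $\cD$ be unitary. Let $a_1,\dots,a_n$ be real numbers such that the $\exp(2\pi ia_\nu)$ are the eigenvalues of its holonomy, and such that the determinant of its parallel transport turns through the angle $2\pi\sum_\nu a_\nu$ in an oriented orthonormal frame of $\gamma^*TM$. Then
\begin{align*}
  i(A_\cD,Q_1)=\sum_{\nu=1}^n(2\lceil a_\nu\rceil-1).
\end{align*}
\end{Lemma}

\begin{proof}
We work in such a frame. The form $Q_1$ stays non-degenerate when we deform $\nabla$ to $d/dt$ through metric connections. The connection $\cD$ is gauge equivalent to $d/dt-2\pi i\diag(a_\nu)$ by a loop in $\mathrm{U}(n)$ whose determinant has degree zero. This loop is contractible, and gauge transformations preserve the nullity. So we may assume that both connections have these standard forms, and we may treat one coordinate at a time.

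On the $m$th Fourier mode $A_\cD$ equals $2\pi(m-a_\nu)|z|^2$, so it is negative for $m<a_\nu$. On the sum of the non-constant modes, the forms $A+s\int(|V|^2-|P|^2)dt$ are non-degenerate for $s\in[0,1]$. So there we may replace $Q_1$ by $A$, which is negative for $m<0$. On the constant mode $Q_1$ has one negative real direction. The difference of the two counts is $2\lceil a_\nu\rceil-1$.
\end{proof}

By this lemma and O3, the number $j(h)=\tfrac12(i(h,Q_1)+n)$ is an integer for every Hermitian $h\in\cQ_\gamma$.

\begin{Definition}\label{def:O}
Let $\cO_\gamma=o(h,Q_1)$, where $h\in\cQ_\gamma$ is any Hermitian form. Let $\rho\colon\cO_\gamma\to\cO_{\rho\gamma}$ be $(-1)^{j(h)}$ times the map induced by $\rho\colon\cH_\gamma\to\cH_{\rho\gamma}$.
\end{Definition}

By O2 and O3 the sets obtained from different $h$ are canonically identified. Near any loop we can choose $h$ continuous and non-degenerate, for instance $A+\lambda\int|z|^2dt$ for suitable $\lambda$. So $\cO$ is a double cover. Since $j(h)-j(h')=\tfrac12i(h,h')$, property O3 shows that the lift of $\rho$ does not depend on $h$.

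\subsection{The Hessian at a critical manifold}

For $\gamma$ in a critical manifold $C$ of length $\ell$ put $RV=R(V,\gamma')\gamma'$. The Hessian of the action at $\gamma$ is $Q_{-R}$, and its nullity is constant on $C$. The next two lemmas compare it with the two polarizations.

\begin{Lemma}\label{lem:legendre}
We have $i(Q_{-R},Q_1)=\ind C$, and there is an isomorphism $o(Q_{-R},Q_1)\cong o(N_C)$ which commutes with $\rho$.
\end{Lemma}

\begin{proof}
We may take $N_C$ to be the sum of the negative eigenspaces of the Jacobi operator $\cJ=-\nabla^2-R$. Let $\Pi$ be the $L^2$-projection onto the sum of the non-positive eigenspaces. Choose $c>0$ such that $\cJ+c\Pi$ is positive over $C\cup\sigma C$, and put $Q'=Q_{-R+c\Pi}$. Positive operators form a convex set, so the segment from $Q'$ to $Q_1$ consists of non-degenerate forms. Hence we may replace $Q_1$ by $Q'$.

If $z$ has $P=\nabla V$, then the bilinear form of $Q_{-R}$ on $(z,z')$ equals $\int\langle\cJ V,V'\rangle dt$. It follows that the splitting
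\begin{align*}
  \cH_\gamma=\{\Pi V=V,\ P=\nabla V\}\oplus\{\Pi V=0\}
\end{align*}
is orthogonal for both $Q_{-R}$ and $Q'$. The two forms agree on the second summand. On the first summand $Q'$ is positive, and the negative space of $Q_{-R}$ is $N_C$. All of this is continuous in $\gamma$ and commutes with $\rho$.
\end{proof}

\begin{Lemma}\label{lem:hermitian}
Over the critical manifolds there is a continuous $\rho$-invariant family of unitary connections $\cD$ with the following properties. The numbers in Lemma~\ref{lem:fourier} are $0$ and the rotation numbers of $C$. We have $i(Q_{-R},A_\cD)=1$, and $o(Q_{-R},A_\cD)$ has a continuous $\rho$-invariant section.
\end{Lemma}

\begin{proof}
Both $\nabla$ and $R$ preserve the splitting of $\gamma^*TM$ into the line spanned by $T=\gamma'/\ell$ and its normal bundle. We treat the two parts separately.

On the tangential part we let $\cD=\nabla$, so that $Q_{-R}=A_\cD-\int|P|^2dt$. On the non-constant modes we can scale the last term to zero through non-degenerate forms. On the constant modes $A_\cD$ vanishes, and $Q_{-R}$ has the negative line spanned by the section with $P=T$ and $V=0$. This section is $\rho$-invariant, because $\rho$ changes the signs of both $P$ and $T$.

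On the normal part we have $Q_{-R}=A_{\cD_0}$, where $\cD_0z=\nabla z-i(P+iRV)$. The parallel sections of $\cD_0$ solve $\nabla V=P$ and $\nabla P=-RV$. So $(V,P)\mapsto(V,P/\ell)$ identifies this part with $\xi$ along $\gamma$. It takes $\omega$ to $\ell\,d\alpha$ and parallel transport to the linearized flow. Thus $J$ becomes an $\omega$-compatible complex structure which is parallel for $\cD_0$ and anti-commutes with $\rho$.

The endomorphism $g=-iJ$ is symplectic, symmetric and positive, and it commutes with $\rho$. So the same holds for $\Phi_s=g^{s/2}$ with $s\in[0,1]$, and $\Phi_1J\Phi_1^{-1}=i$. The connections $\cD_s=\Phi_s\cD_0\Phi_s^{-1}$ preserve $\omega$, and the forms $A_{\cD_s}$ have constant nullity. Hence $i(A_{\cD_0},A_{\cD_1})=0$, and the path gives a continuous $\rho$-invariant element of $o(A_{\cD_0},A_{\cD_1})$. We let $\cD=\cD_1$ on the normal part. This is unitary, and its holonomy is conjugate to $d\varphi_\ell$ on $(\xi,J)$. The path $\Phi_s$ also gives a homotopy between the two trivializations of the determinant along $\gamma$. So the determinant turns through the angle $2\pi\mu\ell$, by Lemma~\ref{lem:mu}.
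\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Let $h=A_\cD$ with $\cD$ as in Lemma~\ref{lem:hermitian}. The three lemmas give
\begin{align*}
  \ind C=i(Q_{-R},h)+i(h,Q_1)=1+\Bigl(-1+\sum_{\nu=1}^{n-1}(2\lceil a_\nu\rceil-1)\Bigr),
\end{align*}
which is (a). They also give $j(h)=j_C$, and isomorphisms
\begin{align*}
  o(N_C)\cong o(Q_{-R},Q_1)\cong o(h,Q_1)
\end{align*}
which commute with the maps induced by $\rho$. The last set is $\cO_\gamma$, and (b) follows from the sign in Definition~\ref{def:O}.
\end{proof}

\section{Reversal and the Equivariant Cohomology of the Loop Space}\label{sec:cohomology}

From now on $M$ is homotopy equivalent to $M_0$, where $M_0$ is $S^3$ or $\C P^2$. In this section we describe the action of $\rho$ on
\begin{align*}
  \mathbf{H}^*=H^*_{S^1}(\Lambda,M;\cO_\Q)
\end{align*}
in two ways, first using the given metric and then using the standard metric on $M_0$. Here $\cO_\Q$ is the rank one rational local system associated with $\cO$. It descends to the Borel construction, which has the same fundamental group as $\Lambda$ because $\Lambda$ is connected and $S^1$ has fixed points. We need the following result.

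\begin{Cited}[Radeschi--Wilking \cite{RW}]\label{thm:RW}
The energy of a simply connected Besse manifold is perfect for $H^*_{S^1}(\Lambda,M;\Q)$. That is, this graded vector space is isomorphic to the sum over all critical manifolds of the rational $S^1$-equivariant cohomology of the disc bundle of $N_C$ relative to its boundary.
\end{Cited}

A smooth homotopy equivalence $M\to M_0$ induces an $\Or(2)$-equivariant map of loop spaces which is a homotopy equivalence of pairs. So equivariant cohomology may be computed on $M_0$. For the standard metric on $M_0$ the critical manifolds are the copies of the unit tangent bundle $Y_0$, which is simply connected. For $S^3$ their indices are $2,6,10,\dots$ and $X_0=Y_0/S^1$ is $S^2\times S^2$. For $\C P^2$ their indices are $1,5,9,\dots$ and $X_0$ is the manifold of flags in $\C^3$. In both cases $X_0$ only has even cohomology. So $H^*_{S^1}(\Lambda,M;\Q)$ is concentrated in degrees congruent to $n-1$ modulo $2$, and it is finite dimensional in each degree.

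\begin{Proposition}\label{prop:graded}
No $X_C$ has rational cohomology in odd degrees. The space $\mathbf{H}^*$ has a $\rho$-invariant filtration, finite in each degree, with associated graded
\begin{align*}
  \bigoplus_C H^{*-\ind C}(X_C;\Q).
\end{align*}
On this $\rho$ maps the summand of $\sigma C$ to that of $C$ by $(-1)^{j_C}\sigma^*$.
\end{Proposition}

\begin{proof}
We first check that $\cO$ is trivial on each $C$. The group $\pi_1(\Lambda)\cong\pi_2(M)$ is torsion free, and $k$-fold iteration of loops induces multiplication by $k$ on it. If $k$ times the length of $C$ is an integer, then the $k$-fold iterate of $C\to\Lambda$ factors through the simply connected space $Y$. So $\pi_1(C)\to\pi_1(\Lambda)$ is trivial.

By Proposition~\ref{prop:sign} the bundle $N_C$ is therefore orientable, and its rank is congruent to $n-1$ modulo $2$. Theorem~\ref{thm:RW} and the Thom isomorphism now give the first statement. They also show that only finitely many critical manifolds have any given index.

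Filter $\Lambda$ by the sublevel sets of $E$. With coefficients in $\cO_\Q$, the manifold $C$ contributes its equivariant cohomology with coefficients in $o(N_C)\otimes\cO_\Q$, shifted by $\ind C$. The map $\theta_C$ trivializes these coefficients, so the contribution is $H^{*-\ind C}(X_C;\Q)$. All contributions lie in degrees of the same parity, so all connecting maps vanish. The action of $\rho$ is given by Proposition~\ref{prop:sign}(b).
\end{proof}

\begin{Lemma}\label{lem:models}
If $M_0=S^3$ then $\mathbf{H}^*$ has Poincar\'e series $t^2(1+t^2)/(1-t^2)$, and $\rho$ acts as a scalar in each degree. If $M_0=\C P^2$ then $\dim\mathbf{H}^1=1$ and $\dim\mathbf{H}^3=2$, and $\rho$ has both eigenvalues $+1$ and $-1$ on $\mathbf{H}^3$.
\end{Lemma}

\begin{proof}
For $S^3$ the space $\Lambda$ is simply connected. So $\cO$ is trivial and the lift of $\rho$ is a global sign, and we may replace $M$ by the round sphere. The Poincar\'e series is then $t^2(1+t^2)^2/(1-t^4)$. By Lemma~\ref{lem:lef} we have $\sigma^*=(-1)^m$ on $H^{2m}(X_0;\Q)$. So in Proposition~\ref{prop:graded} the involution $\rho$ acts as $(-1)^{j_C+m}$ on a summand of total degree $2(j_C+m)-2$, and this sign only depends on the degree.

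For $\C P^2$ we transport $\cO$ to the loop space of $M_0$. Over the first critical manifold $Y_0$ both $\cO$ and the negative bundle are trivial, and $\rho$ acts on their tensor product by a global sign. The other critical manifolds have index at least $5$. So $\mathbf{H}^1\cong H^0(X_0;\Q)$ and $\mathbf{H}^3\cong H^2(X_0;\Q)$, with $\rho=\pm\sigma^*$. In the Gysin sequence
\begin{align*}
  0\to\Q e\to H^2(X_0;\Q)\to H^2(Y_0;\Q)\to0
\end{align*}
$\sigma$ acts as $-1$ on the first term. It acts as $+1$ on the last term, which is one dimensional and pulled back from $\C P^2$.
\end{proof}

\section{The Complex Projective Plane}\label{sec:cp2}

In this section we show that the sign in Proposition~\ref{prop:graded} leaves no room for a short geodesic when $M_0=\C P^2$.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\C P^2$]
All indices are odd. Since $\dim\mathbf{H}^1=1$, there is exactly one critical manifold $C$ of index $1$. Being unique it is symmetric, so $X_C$ is not a point and $e\neq0$ in $H^2(X_C;\Q)$. Since $\dim\mathbf{H}^3=2$, the second Betti number of $X_C$ is $1$ or $2$.

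Assume that it is $1$. Then there is exactly one critical manifold $C'$ of index $3$. It is symmetric, and $j_{C'}=j_C+1$. The associated graded of $\mathbf{H}^3$ is spanned by $e\in H^2(X_C;\Q)$ and $1\in H^0(X_{C'};\Q)$. On the first $\rho$ acts as $-(-1)^{j_C}$, and on the second as $(-1)^{j_{C'}}$. These signs are equal, which contradicts Lemma~\ref{lem:models}.

So the second Betti number is $2$, and by the same lemma $\sigma$ has trace $0$ on $H^2(X_C;\Q)$. In particular $X_C$ has dimension $4$ or $6$. If the dimension were $4$ then $\sigma$ would fix $e^2$, and its Lefschetz number would be $1+0+1$. This contradicts Lemma~\ref{lem:lef}. Hence $C$ is all of $Y$, and its length is an integer $m$.

Now assume that $\gamma$ is a closed geodesic of length $1/k$ with $k\geq2$. Iteration embeds its negative space into that of $\gamma^{km}\in C$, so $\gamma$ has index at most $1$. It therefore lies in a second critical manifold of index $1$, which is impossible. So $M$ is Zoll.
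\end{proof}

\section{The Short Geodesics on the 3-Sphere}\label{sec:exceptional}

In this section and the next we let $M_0=S^3$, and we assume for contradiction that $M$ is not Zoll. Here we prove the following proposition.

\begin{Proposition}\label{prop:single}
The points of $Y$ with non-trivial stabilizer form a single connected $3$-manifold $C$, on which the stabilizer is $\Z/k$ for a constant $k\geq2$. The map $C\to X_C$ is a circle bundle over $S^2$ with even Euler number. There is exactly one critical manifold of length $r/k$ for each $r\geq1$, and there are no others. Its index is $2$ for $r=1$, it is $4$ for $r=2$, and it is at least $6$ for $r\geq3$.
\end{Proposition}

\begin{Lemma}\label{lem:slots}
Every critical manifold is symmetric and has dimension $3$ or $5$. A critical manifold of length $\ell$ has index $2\lceil\mu\ell\rceil-2$, and we have
\begin{align}\label{eq:slots}
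  \sum_{\dim C=3}t^{\ind C}+\sum_{\dim C=5}(1+t^2)\,t^{\ind C}=t^2+t^4+t^6+\cdots .
\end{align}
\end{Lemma}

\begin{proof}
If $\sigma C\neq C$, then $\rho$ exchanges two summands of degree $\ind C$ in Proposition~\ref{prop:graded}. This is impossible since $\rho$ is a scalar in each degree. So $C$ is symmetric, and by Lemma~\ref{lem:lef} it is not a circle. At least one of its two rotation numbers is then an integer, so Equation~\eqref{eq:j} gives $j_C=\lceil\mu\ell\rceil$. The index formula follows from Proposition~\ref{prop:sign}(a).

If $\dim C=3$ then $X_C$ is a closed oriented surface without odd cohomology, hence a sphere. If $\dim C=5$ then $X_C=X$. Since $Y$ has the cohomology of $S^2\times S^3$, the Gysin sequence shows that $X$ has Poincar\'e polynomial $(1+t^2)^2$. Equation~\eqref{eq:slots} follows from Proposition~\ref{prop:graded} and Lemma~\ref{lem:models} after dividing by $1+t^2$.
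\end{proof}

Let $v\in Y$ have stabilizer $\Z/k$ with $k\geq2$, and let $C$ be the component of the fixed set of $\varphi_{1/k}$ containing $v$. The action is effective, so $C$ has dimension $3$. All points of $C$ have stabilizer exactly $\Z/k$. Indeed, a point with a larger stabilizer would lie in a closed $3$-manifold fixed by the larger group. This would be all of $C$, including $v$.

So the points with non-trivial stabilizer form finitely many disjoint $3$-manifolds, which we call \emph{exceptional}. Each is a principal bundle for $S^1/(\Z/k)$ over a sphere $\Sigma=X_C$. We orient $\Sigma$ by $d\alpha$ and let
\begin{align*}
  d=k\langle e,[\Sigma]\rangle>0
\end{align*}
be the Euler number.

\begin{Lemma}\label{lem:even}
The number $d$ is even.
\end{Lemma}

\begin{proof}
The involution $\sigma$ is free on $\Sigma$ and reverses its orientation, and it reverses the orientation of the fibers. So $C\to\Sigma$ is pulled back from an $\Or(2)$-bundle over $\Sigma/\sigma\cong\R P^2$ whose orientation character is that of $\R P^2$. The twisted Euler number of this bundle is an integer, and it is multiplied by $2$ under the covering.
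\end{proof}

\begin{Lemma}\label{lem:unique}
There is only one exceptional $3$-manifold.
\end{Lemma}

\begin{proof}
The normal bundle $\nu$ of an exceptional $C$ is a complex line bundle on which $\Z/k$ acts faithfully. Choose $\Or(2)$-equivariant tubular neighborhoods. The $k$th power map on the fibers of $\nu$ then makes $X$ a smooth closed oriented $4$-manifold on which $\sigma$ is smooth, and the normal bundle of $\Sigma$ in $X$ is induced by $\nu^{\otimes k}$.

The involution $\sigma$ is free and orientation preserving on $X$. By Lemma~\ref{lem:lef} it acts as $-1$ on the two dimensional space $H^2(X;\Q)$. So $X/\sigma$ has no rational cohomology in degree $2$. The signature is multiplicative under finite coverings, so $X$ has signature $0$.

Over $C$ the bundle $\xi$ is the sum of $\nu$ and the pullback of $T\Sigma$. So Lemma~\ref{lem:mu} gives $\mu d/k=2+\langle c_1(\nu),[\Sigma]\rangle$, and therefore
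\begin{align*}
  \Sigma\cdot\Sigma=k\langle c_1(\nu),[\Sigma]\rangle=\mu d-2k .
\end{align*}
By Lemma~\ref{lem:slots} the critical manifold $C$ of length $1/k$ has index at least $2$, which means that $\mu>k$. By Lemma~\ref{lem:even} we have $d\geq2$. Hence $\Sigma\cdot\Sigma>0$. Two disjoint spheres with this property would make the intersection form positive definite, which it is not.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:single}]
The first two statements have been proved. The fixed set of $\varphi_\ell$ is $Y$ if $\ell$ is an integer, it is $C$ if $\ell$ is any other multiple of $1/k$, and otherwise it is empty. By Lemma~\ref{lem:slots} the index is non-decreasing in the length, and by Equation~\eqref{eq:slots} no two critical manifolds have the same index. The shortest one has dimension $3$. So the equation forces the two lowest indices to be $2$ and $4$.
\end{proof}

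\begin{Remark}
The situation in Proposition~\ref{prop:single} does occur for Reeb flows on $S^2\times S^3$. An example is the periodic flow on the link of $z_0^2+z_1^2+z_2^2+z_3^{2k}$, with complex conjugation in the role of $\sigma$. Uebele \cite{Ueb} distinguished these contact manifolds by using a $\Z/2$-symmetry to show that certain differentials vanish modulo $2$. The next section is in the same spirit, although the symmetry we use is different.
\end{Remark}

\section{The Doubled Geodesic and the Proofs of the Main Results}\label{sec:double}

In this section we rule out the situation in Proposition~\ref{prop:single} and then prove the corollaries. Homology and cohomology now have coefficients in $\F_2$. Let $\tau$ be the half rotation $(\tau\gamma)(t)=\gamma(t+\tfrac12)$. Let $\psi\colon\Lambda\to\Lambda$ be the map which traverses a loop twice. It is a diffeomorphism onto the fixed set of $\tau$, and it multiplies the energy by $4$.

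\begin{Lemma}\label{lem:loops}
We have $H_3(\Lambda,M)=0$, and $\psi$ induces zero on $H_2(\Lambda,M)$.
\end{Lemma}

\begin{proof}
We may assume that $M=S^3$. The group structure gives $\Lambda\cong S^3\times\Omega S^3$, so $H_*(\Lambda,M)=H_*(S^3)\otimes\widetilde H_*(\Omega S^3)$. This vanishes in degree $3$, and in degree $2$ it is the image of $H_2(\Omega S^3)$. On based loops $\psi$ is the squaring map, which is multiplication by $2$ on $\pi_2(\Omega S^3)=H_2(\Omega S^3;\Z)$.
\end{proof}

Choose $0<c_0<(1/k)^2<c_1<(2/k)^2$, and put $\Lambda_i=\{E\leq c_i\}$. Then $M\subset\Lambda_0$ is a homotopy equivalence, and $\Lambda_1$ is obtained from $\Lambda_0$ by attaching the disc bundle of the rank $2$ bundle $N_C$. The involution $\tau$ acts on $C$ as $\varphi_{1/2k}$, which is free. So the Thom isomorphism gives
\begin{align*}
  H^*(\Lambda_1,\Lambda_0)=H^{*-2}(C)\cdot U
  \qquad\text{and}\qquad
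  H^*_\tau(\Lambda_1,\Lambda_0)=H^{*-2}(C/\tau)\cdot U ,
\end{align*}
where $U$ denotes the Thom class in either theory. Let $w\in H^1_\tau(\mathrm{pt})$ be the generator, and let $\tr\colon H^*\to H^*_\tau$ be the transfer.

The spaces $C$ and $C/\tau$ are circle bundles over $S^2$ with Euler numbers $d$ and $2d$. Since $d$ is even, both have first homology $\F_2$, generated by a fiber. Let $\beta\in H^1(C)$ be the generator. The preimage of a fiber of $C/\tau$ is a single fiber of $C$, so $\tr\beta$ and $w$ are both non-zero on it. Hence
\begin{align}\label{eq:transfer}
  \tr(\beta U)=wU .
\end{align}

Fix $\gamma\in C$ of length $1/k$, and let $W$ be the negative space at $\psi(\gamma)$. It has dimension $4$, and it splits as $W_+\oplus W_-$ with $\tau=\pm1$ on $W_\pm$. The summand $W_+$ is a negative space for $E$ on the fixed set of $\tau$. So its dimension is the index of $\gamma$, and both summands have dimension $2$.

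Map a small disc $D\subset W$ into $\Lambda$ by the exponential map, and apply the negative gradient flow of $E$ for a long time. This gives a $\tau$-equivariant map $u\colon D\to\Lambda$. There are no critical values between $c_1$ and $(2/k)^2$, so $u$ takes $S=\partial D$ into $\Lambda_1$. The circle $S_+=S\cap W_+$ stays in the fixed set of $\tau$, which contains no non-constant critical point of energy less than $(2/k)^2$. So $u$ takes $S_+$ into $\Lambda_0$.

\begin{Lemma}\label{lem:boundary}
The class $u_*[S]\in H_3(\Lambda_1,\Lambda_0)$ is zero.
\end{Lemma}

\begin{proof}
The complement $S-S_+$ is the product of an open disc in $W_+$ with a circle in $W_-$, on which $\tau$ is antipodal. So $H^*_\tau(S,S_+)$ is the compactly supported cohomology of $\R^2\times\R P^1$. It follows that $\tr\colon H^3(S,S_+)\to H^3_\tau(S,S_+)$ is an isomorphism. It also follows that a class in $H^2_\tau(S,S_+)$ vanishes if it evaluates to zero on one hemisphere $B\subset S$ bounded by $S_+$.

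In $H_2(D,S_+)$ the class of $B$ equals that of the disc $D\cap W_+$. The map $u$ takes this disc into the image of $\psi$, and it takes the boundary into $\psi(\{E\leq c_0/4\})$. So the image of $u_*[B]$ in $H_2(\Lambda,\Lambda_0)$ lies in the image of $\psi_*$, and it vanishes by Lemma~\ref{lem:loops}. All critical manifolds outside $\Lambda_1$ have index at least $4$, so $H_2(\Lambda_1,\Lambda_0)\to H_2(\Lambda,\Lambda_0)$ is injective. Hence $u_*[B]=0$, and so $u^*U=0$ in $H^2_\tau(S,S_+)$.

By Equation~\eqref{eq:transfer} we get $\tr(u^*(\beta U))=w\,u^*U=0$, and thus $u^*(\beta U)=0$. This proves the lemma since $\beta U$ generates $H^3(\Lambda_1,\Lambda_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $S^3$]
Assume that $M$ is not Zoll, and consider the exact sequence
\begin{align*}
  H_4(\Lambda,\Lambda_1)\xrightarrow{\ \partial\ }H_3(\Lambda_1,\Lambda_0)\longrightarrow H_3(\Lambda,\Lambda_0).
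\end{align*}
The middle group is $H_1(C)=\F_2$, and the last is zero by Lemma~\ref{lem:loops}. By Proposition~\ref{prop:single} the first group is generated by $u_*[D]$. Indeed, the critical manifold containing $\psi(\gamma)$ is connected of index $4$, and all higher ones have index at least $6$. So $\partial=0$ by Lemma~\ref{lem:boundary}, which contradicts exactness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
The spheres are covered by \cite{GG}, Theorem~\ref{thm:main} and \cite{RW}. By the Bott--Samelson theorem \cite{FLS}, a simply connected Besse manifold of dimension at most five is a homotopy sphere or a homotopy $\C P^2$. Homotopy spheres of dimension four and five are homeomorphic to spheres, by the theorems of Freedman and Smale. So the same three results cover all cases.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rp3}]
As in \cite{LS}, we reduce to the Blaschke conjecture for spheres. The double cover is Zoll by Theorem~\ref{thm:main}, and we scale its prime geodesics to have length $1$. Their index is $2$ by Proposition~\ref{prop:graded} and Lemma~\ref{lem:models}, so their rotation numbers have sum $2$.

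Let $\gamma$ be a shortest non-contractible loop in $\R P^3$. It is a prime geodesic of index $0$, and its double lifts to a prime geodesic. So $\gamma$ has length $\tfrac12$, and its rotation numbers satisfy $a_1+a_2=1$. Proposition~\ref{prop:sign}(a) gives $\lceil a_1\rceil+\lceil a_2\rceil=1$, so both are integers. Thus the finite order map $\varphi_{1/2}$ has a fixed point at which its derivative is the identity, and so it is the identity.

Every geodesic therefore closes up at length $\tfrac12$ and is homotopic to $\gamma$, so it is a shortest non-contractible loop. In the double cover this says that all geodesics from any point $p$ reach the other lift of $p$ at time $\tfrac12$, and are minimizing until then. A sphere with this property is round, by the work of Berger, Kazdan, Weinstein and Yang (see \cite[Appendix D]{Bes} and \cite{Yan}).
\end{proof}

\end{document}
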